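\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\newcommand{\ZZ}{\mathbb Z}\newcommand{\CC}{\mathbb C}\newcommand{\GG}{\mathbb G}
\newcommand{\A}{\mathcal A}\newcommand{\E}{\mathcal E}\newcommand{\D}{\mathcal D}
\newcommand{\N}{\mathcal N}\newcommand{\Oo}{\mathcal O}\newcommand{\Ss}{\mathcal S}
\newcommand{\gl}{\mathfrak{gl}}\newcommand{\p}{\mathfrak p}\newcommand{\m}{\mathfrak m}
\newcommand{\bN}{{\mathbf N}}\newcommand{\G}{\Gamma}\newcommand{\La}{\Lambda}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ann}{Ann}\DeclareMathOperator{\trdeg}{trdeg}

\begin{document}

\title[Ideals of the affine Yangian of $\gl_1$]
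 {The ideals of the affine Yangian of $\gl_1$ and of the elliptic Hall algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
 We determine all two-sided ideals in the central quotients of the affine Yangian
 and of the quantum toroidal algebra of $\gl_1$, for generic parameters.
 The nonzero ideals of the elliptic Hall algebra are in bijection with the finite subsets of $\ZZ_+^3$.
 Each proper quotient is a finite product of simple algebras of difference operators
 in three kinds of variables. The same description holds for the affine Yangian
 at a countable set of central charges, and all remaining central quotients of either algebra are simple.
 We deduce the prime and primitive spectra of both algebras, a presentation of the spherical
 double affine Hecke algebra of $GL_N$, and the classification of generic elliptic Hall algebras up to isomorphism.
\end{abstract}

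\maketitle

\section*{Introduction}

 The purpose of this article is to find the quotients of two algebras.
 The first is the affine Yangian $\ddot{Y}_{h_1,h_2,h_3}(\gl_1)$ of~\cite{MO,SV2}.
 The second is the quantum toroidal algebra $\ddot{U}_{q_1,q_2,q_3}(\gl_1)$,
 a central extension of the elliptic Hall algebra $\E$ of~\cite{BS}.
 We start from the loop presentations in~\cite{T} and treat both algebras by one argument.
 The parameters are generic in the sense of~\cite[Section 7]{T}:
 they generate a free abelian group of rank two.

 Two kinds of facts about ideals of these algebras are known.
 On the one hand, certain large representations are faithful, see~\cite{SV2} and~\cite[Section 6.4]{T}.
 On the other hand, there are proper quotients at level zero.
 Schiffmann and Vasserot~\cite{SV1} mapped $\E$ onto the spherical double affine Hecke algebra of $GL_N$ for every $N$.
 The symmetry in the three parameters gives three such families, and the formal coproduct mixes them into
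 algebras $A_\bN$ indexed by $\bN=(N_1,N_2,N_3)\in\ZZ_+^3$.
 Operators with two kinds of variables were studied by Sergeev and Veselov~\cite{SeV}.
 The family with three indices appears, in the additive case, in the work of
 Gaiotto and Rap\v{c}\'ak~\cite{GR} on M2-branes.
 Our main result, Theorem~\ref{main}, says that these constructions account for every ideal:

\noindent
 - Each $A_\bN$ is simple, and the quotients of $\E$ by nonzero ideals are exactly
 the finite products of distinct $A_\bN$.

\noindent
 - The same holds for the affine Yangian with central charge $(0,c_1)$,
 where $\bN$ now runs over the solutions of $N_1/h_1+N_2/h_2+N_3/h_3=c_1$.

\noindent
 - Every other central quotient is simple, apart from a sign twist of $\E$.
 All its nonzero representations are therefore faithful.

 The closest earlier results that we know of concern either Cherednik algebras of a fixed rank~\cite{BEG,L}
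 or enveloping algebras of infinite dimensional Lie algebras.
 Penkov and Petukhov~\cite{PP} found the primitive ideals of $U(\mathfrak{sl}_\infty)$.
 Iyudu and Sierra~\cite{IS} proved that the proper quotients of the enveloping algebra of the Witt algebra
 have polynomial growth. Biswal and Sierra~\cite{BiS} proved that the central quotients of nonzero level
 are simple for affine Lie algebras. We are not aware of an earlier classification of ideals
 for a toroidal algebra or an affine Yangian.

 Our method uses weights. A nonzero ideal bounds the number of poles of every weight of the quotient.
 Zeros and poles lie on triangular lattices, and the currents $e,f$ change them by local moves.
 We show that a bounded configuration can always be pulled apart into copies of three \emph{rhombi},
 which are the weights of the vector representations. The horizontal subalgebra then shows that an
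 ideal is detected at weights whose rhombi are in general position, where everything can be computed.

 The sections have the following content.

$\bullet$
 In Section 1, we fix a common notation for the two algebras.

$\bullet$
 In Section 2, we define the algebras $A_\bN$ and state the main theorem.

$\bullet$
 In Section 3, we study representations whose weights have a bounded number of poles.

$\bullet$
 In Section 4, we prove that every proper quotient has strong finiteness properties
 with respect to the Cartan subalgebra.

$\bullet$
 In Section 5, we prove the main theorem.

$\bullet$
 In Section 6, we give applications and treat the second central charge of $\E$.

$\bullet$
 The Appendices contain the lattice argument and the computations with currents.


\section{Basic definitions}

\subsection{The two algebras}$\ $

 In the \emph{Yangian case}, let $h_1+h_2+h_3=0$ and put
  $$\GG=\GG_a,\quad R=\CC[x],\quad \eta_i=h_i,\quad \varpi=dz/h_1h_2h_3.$$
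 In the \emph{toroidal case}, let $q_1q_2q_3=1$ and put
  $$\GG=\GG_m,\quad R=\CC[x^{\pm1}],\quad \eta_i=q_i,\quad \varpi=dz/z(1-q_1)(1-q_2)(1-q_3).$$
 The group operations of $\GG$ are written $\oplus,\ominus$.
 \emph{We assume throughout that the subgroup $\La$ generated by $\eta_1,\eta_2,\eta_3$ is isomorphic to $\ZZ^2$.}
 Inside $\La$ we use additive notation. Set
  $$\zeta(x,y)=\prod_{i=1}^3\bigl(x-(y\oplus\eta_i)\bigr),\qquad
    \phi_x(z)=-\frac{\zeta(x,z)}{\zeta(z,x)}=\prod_{i=1}^3\frac{z-(x\ominus\eta_i)}{z-(x\oplus\eta_i)}.$$

 The generators are $e_k,f_k$ (for $x^k\in R$) and the pairwise commuting coefficients of $\psi(z)$.
 In the Yangian case, $\psi(z)=1+h_1h_2h_3\sum_{k\geq0}\psi_kz^{-k-1}$.
 In the toroidal case, $\psi(z)$ stands for the two series $\psi^\pm(z)=\psi_0^{\pm1}+\sum_{k>0}\psi_{\pm k}z^{\mp k}$.
 Define linear maps $e,f,\Psi$ on $R$ by $e(x^k)=e_k$, $f(x^k)=f_k$, and by letting $\Psi(g)$ be the coefficient of $dz/z$ in
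 $g(z)\psi(z)\varpi$, respectively in $g(z)(\psi^+(z)-\psi^-(z))\varpi$.

 A word $w=w_1\cdots w_n$ in the letters $e,f,\Psi$ defines a linear map on $R_n=R^{\otimes n}$ by
 $w(g_1\otimes\cdots\otimes g_n)=w_1(g_1)\cdots w_n(g_n)$. Each letter carries its own variable,
 which it keeps when letters are reordered. The relations of~\cite[Section 1]{T} are
\begin{gather}
 \zeta(x,y)e(x)e(y)=-\zeta(y,x)e(y)e(x),\qquad \zeta(y,x)f(x)f(y)=-\zeta(x,y)f(y)f(x),\tag{R1}\\
 [e(g),f(g')]=\Psi(gg'),\tag{R2}\\
 \psi(z)e(x)=\phi_x(z)e(x)\psi(z),\qquad \psi(z)f(x)=\phi_x(z)^{-1}f(x)\psi(z),\tag{R3}
\end{gather}
 together with cubic relations. For $e$ these are $\mathrm{Sym}\,[e_{i_1},[e_{i_2},e_{i_3+1}]]=0$ in the Yangian case and
 $\mathrm{Sym}\,[e_{i_1},[e_{i_2+1},e_{i_3-1}]]=0$ in the toroidal case, and the same for $f$.
 Relations (R1) and (R3) are equalities of linear maps on $R_2$ and $R$.
 By (R3), both relations (R1) remain true when the letter with the variable $x$ is replaced by $\Psi$.

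 We denote by $\A$ the quotient in which the central generators take numerical values:
 $(\psi_0,\psi_1)=(c_0,c_1)$ in the Yangian case, and $\psi_0=c$ in the toroidal case.
 For $c=1$ this is the elliptic Hall algebra $\E$, see~\cite{S}.
 Changing the signs of $f$ and $\psi$ identifies $c=-1$ with $c=1$, so we exclude $c=-1$ from now on.

\subsection{Some properties of $\A$}$\ $

 Let $\G\subset\A$ be generated by the coefficients of $\psi(z)$, or equivalently by $\Psi(R)$.
 Put $\A^+_n=e^n(R_n)$, $\A^-_n=f^n(R_n)$ and $\Sigma_n=R_n^{\mathfrak S_n}$.
 We use the following known facts.

\begin{prop}\label{known}
 (a) $\G$ is a polynomial algebra in elements $t_m$, where $m\geq0$ in the Yangian case and $m\neq0$ in the toroidal case,
 such that $[t_m,e(g)]=e(x^mg)$ and $[t_m,f(g)]=-f(x^mg)$.

\noindent
 (b) Multiplication gives an isomorphism $\bigoplus_{a,b}\A^-_a\otimes\A^+_b\otimes\G\simeq\A$.

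\noindent
 (c) $\A^\pm_n$ is a torsion free $\Sigma_n$-module of rank one, and the maps $e^n,f^n$ are $\Sigma_n$-linear.

\noindent
 (d) $\E$ has an automorphism which maps $\G$ to a subalgebra containing $e_0$ and $f_0$.
\end{prop}

 For (a) and (b), see~\cite[Section 1]{T}. The $t_m$ are linear combinations of the coefficients of $\log\psi(z)$.
 In the Yangian case they exist because the coefficient of $z^{-m-3}$ in $\log\phi_x(z)$ has degree exactly $m$.
 Part (c) restates the embedding into the shuffle algebra, see~\cite{N} and~\cite[Section 7]{T}.
 Part (d) comes from the $SL_2(\ZZ)$-action of~\cite{BS,M}.
 The relations also show that $\A$ has an anti-involution $\theta$ which fixes $\G$ and exchanges $e_k$ with $f_k$.

 The next identity turns a letter $e$ into a letter $\Psi$.
 Let $w=\Psi^pe^b$ with $b\geq1$ have the variables $x_1,\ldots,x_n$, and let an extra letter $f$ have the variable $z$. Put
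  $$H=\prod_{j>p+1}(z-x_j),\qquad D=\prod_{i\leq p}(-\zeta(x_i,z)),\qquad D'=\prod_{i\leq p}\zeta(z,x_i).$$
 Then, for all $G\in R_n$,
\begin{equation}\label{convert}
  wf(GHD')-fw(GHD)=\Psi^{p+1}e^{b-1}\bigl((GHD')|_{z=x_{p+1}}\bigr).
\end{equation}
 Indeed, $fw(GHD)=\Psi^pfe^b(GHD')$ by (R1), and $H$ kills all but the first of the $b$ commutators (R2).

\subsection{Weights and divisors}\label{divisors}$\ $

 The letter $K$ always denotes an algebraically closed extension of $\CC$, and $R_K=R\otimes K$.
 A \emph{weight} is a homomorphism $\psi:\G\to K$, which we identify with the image of $\psi(z)$.
 Every prime ideal of $\G$ is the kernel of a weight.
 A weight is \emph{rational} if its series are the expansions of one rational function.
 This happens exactly when the functional $\Psi$ kills a nonzero ideal of $R_K$.
 The largest such ideal is then generated by the denominator of $\psi$, and
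  $$\Psi(g)=\sum_{a\in\GG(K)}\Res_{z=a}g(z)\psi(z)\varpi.$$

 We shall use the following remark twice. Let $\chi$ be a functional on a commutative $K$-algebra $S$, and
 let $\mathfrak r$ be the largest ideal in its kernel. The form $\chi(gg')$ on $S/\mathfrak r$ is nondegenerate,
 and so are its tensor powers. Hence
\begin{equation}\label{nondeg}
  \chi^{\otimes n}(G\cdot S^{\otimes n})=0\ \Longrightarrow\ G=0\ \text{in}\ (S/\mathfrak r)^{\otimes n}.
\end{equation}

 A \emph{divisor} is a finitely supported function $d:\GG(K)\to\ZZ$. Its \emph{degree} is $\sum d(a)$, and its \emph{norm} is $\sum|d(a)|$.
 The divisor of a rational weight records the orders of its poles, with zeros counted negatively.
 It has degree zero and determines the weight. For $\{i,j,k\}=\{1,2,3\}$, put
  $$\rho^i_u(z)=\frac{(z-(u\oplus\eta_j))(z-(u\oplus\eta_k))}{(z-u)(z-(u\ominus\eta_i))},
    \qquad\text{so that}\qquad \rho^i_u\phi_u=\rho^i_{u\oplus\eta_i}.$$
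 The divisor $\varrho^i_u$ of $\rho^i_u$ is the \emph{rhombus of color $i$ at $u$}.
 The divisor $\beta_a$ of $\phi_a$ is the \emph{box at $a$}.
 Boxes are linearly independent, since $\ZZ[\La]$ is a domain.
 Two divisors are \emph{congruent} if they differ by an integer combination of boxes.
 We view $\La$ as the triangular lattice with $|\eta_i|=1$.
 Points in different cosets of $\La$ are at infinite distance.

 Let $\ell_i:\La\to\ZZ$ be a surjection with kernel $\ZZ\eta_i$.
 A divisor $\delta$ on $\La$ is \emph{balanced} if $\sum\delta(\lambda)=0$ and $\sum\delta(\lambda)\lambda=0$.
 Its \emph{type} is then the vector with the three coordinates
  $$N_i(\delta)=-\frac12\sum_{\lambda}\delta(\lambda)\ell_i(\lambda)^2.$$
 Both notions are invariant under translations, so they make sense on any coset of $\La$.
 A box is balanced of type $0$. A rhombus of color $i$ is balanced, and its type is the $i$th unit vector.

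\begin{defn}
 A divisor is \emph{positive} if each of its nonzero restrictions to a coset of $\La$
 is balanced, with type in $\ZZ_+^3\setminus\{0\}$. Its type is the sum of these types.
 A weight is positive if it is rational with a positive divisor.
\end{defn}


\section{Difference operators and the main theorem}

\subsection{The algebras $A_\bN$}$\ $

 Let $\bN\in\ZZ_+^3$ and $N=N_1+N_2+N_3$. Give the indices $s=1,\ldots,N$ colors $i_1\leq\cdots\leq i_N$,
 with the color $i$ used $N_i$ times. For $u\in\GG(K)^N$, set
  $$\psi_u(z)=\prod_{s=1}^N\rho^{i_s}_{u_s}(z).$$
 Let $\N$ be the set of $\bN$ for which $\psi_u$ has the central charge of $\A$. Explicitly:

$\circ$
 in the Yangian case, $\N=\{\bN\mid \sum_iN_i/h_i=c_1\}$ if $c_0=0$, and $\N=\emptyset$ otherwise;

$\circ$
 in the toroidal case, $\N=\ZZ_+^3$ if $c=1$, and $\N=\emptyset$ otherwise.

 Let $\D_\bN$ be the algebra generated by $\CC(x_1,\ldots,x_N)$ and commuting invertible elements $T_s$, where
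 $x_sT_s=T_s(x_s\oplus\eta_{i_s})$ and $T_s$ commutes with the other variables.
 It is a simple domain, being the skew group ring of a faithful action of $\ZZ^N$ on a field. Put
  $$E_s=T_s\prod_{t<s}\rho^{i_t}_{x_t}(x_s),\qquad r_s=\Res_{z=x_s}\psi_x(z)\varpi.$$

\begin{prop}\label{piN}
 For $\bN\in\N$, there is a homomorphism $\pi_\bN:\A\to\D_\bN$ such that
\begin{equation}\label{formulas}
  \psi(z)\mapsto\psi_x(z),\qquad e(g)\mapsto\sum_sE_s\,g(x_s),\qquad f(g)\mapsto-\sum_sg(x_s)r_sE_s^{-1}.
\end{equation}
\end{prop}

\begin{rem}\label{exist}
 This is not new. The formulas describe the tensor product, under the formal coproduct, of $N$ vector representations
 with independent spectral parameters, see~\cite{FFJMM}, \cite[Section 4]{T} and~\cite{GR}.
 The vector representations of colors $2$ and $3$ are obtained by permuting the parameters.
 Our normalization~\eqref{formulas} follows by applying Proposition~\ref{rigid} to this tensor product,
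 on which the simple ring $\D_\bN$ acts faithfully.
\end{rem}

\begin{defn}
 We set $A_\bN=\pi_\bN(\A)$, $P_\bN=\ker\pi_\bN$ and $\p_\bN=P_\bN\cap\G$.
\end{defn}

 Thus $\p_\bN$ is the kernel of $\psi_u$ for algebraically independent $u_1,\ldots,u_N$.
 It is nonzero, because $\G/\p_\bN$ has transcendence degree $N$. Note that $A_{(0,0,0)}=\CC$.

\subsection{Classification of ideals}$\ $

\begin{thm}\label{main}
 The map $F\mapsto P_F=\bigcap_{\bN\in F}P_\bN$ is a bijection from the finite subsets of $\N$
 onto the nonzero two-sided ideals of $\A$. We have
  $$\A/P_F\simeq\prod_{\bN\in F}A_\bN,$$
 and each $A_\bN$ is a simple domain. Every ideal of $\A$ is generated by its intersection with $\G$.
 In particular, $\A$ is simple if and only if $\N=\emptyset$.
\end{thm}

 The proof is completed in Section~\ref{end}.

\begin{rem}
 We make no claim at resonant parameters, where $\La$ has smaller rank.
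 A different answer is to be expected there, since Cherednik algebras of type $A$ then acquire proper ideals, see~\cite{L}.
\end{rem}


\section{Rational representations}

\subsection{Local operators}$\ $

\begin{defn}
 A vector of an $\A\otimes K$-module is \emph{finite} if it lies in a finite dimensional $\G$-stable subspace $U$
 such that $e(R)U$ and $f(R)U$ span finite dimensional spaces. A module is \emph{rational} if all its vectors are finite.
\end{defn}

\begin{lem}\label{finite}
 The finite vectors of any $\A\otimes K$-module form a submodule.
\end{lem}

\begin{proof}
 Let $U$ be as above. By Proposition~\ref{known}(a), the $g\in R_K$ with $e(g)U=f(g)U=0$ form an ideal.
 It has finite codimension, so it is generated by some $Q\neq0$. The span of $e(R)U$ is $\G$-stable.
 By (R1) and (R2), the words $ee$ and $fe$, applied to $U$, kill the ideals
 $(Q(x_2),\zeta(x_1,x_2)Q(x_1))$ and $(Q(x_2),(x_1-x_2)Q(x_1))$ respectively.
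 Both have finite codimension, so $e(R)U$ consists of finite vectors. The case of $f(R)U$ is the same.
\end{proof}

 A rational module $M$ is the direct sum of its generalized weight spaces $M_\psi$.
 Since $\Psi(Q^2R_K)U=0$, the series $\psi(z)$ acts on $U$ by a rational function.
 For a word $w$ and $v\in M$, the map $G\mapsto w(G)v$ kills an ideal of finite codimension, so it is a sum of local contributions.
 In particular, $e=\sum_ae_a$, $f=\sum_af_a$ and $\Psi=\sum_a\Psi_a$, where $a\in\GG(K)$ and
 each summand is defined on the local ring at $a$.
 The relations (R1), (R2) and~\eqref{convert} hold for the local operators, and
  $$e_a(g)M_\psi\subset M_{\psi\phi_a},\qquad f_a(g)M_\psi\subset M_{\psi\phi_a^{-1}},\qquad
    \Psi_a(g)=\Res_{z=a}g(z)\psi(z)\varpi.$$

\begin{lem}\label{poles}
 Let $\psi$ be a weight of a rational module $M$, with a pole of order $k>0$ at $a$.

\noindent
 (a) If $\psi\phi_a^{-1}$ is not a weight of $M$, then $\psi\phi_a,\ldots,\psi\phi_a^k$ are weights of $M$.

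\noindent
 (b) If $k=1$, then $\Psi_a(1)$ is invertible on $M_\psi$. In that case $e_a(1)$ is injective on $M_\psi$
 if $\psi\phi_a^{-1}$ is not a weight, and $f_a(1)$ is injective on $M_\psi$ if $\psi\phi_a$ is not a weight.
\end{lem}

\begin{proof}
 (a) Let $v\in M_\psi$ be an eigenvector of $\G$. It is killed by $f_a$. Suppose that $e_a^k(G)v=0$ for all $G$.
 The factors $D,D'$ in~\eqref{convert} are invertible at $(a,\ldots,a)$. By induction on $p$, we get
 $\Psi_a^pe_a^{k-p}(G)v=0$ whenever $G$ is divisible by $\prod_{i\leq p}\prod_{j>i}(x_i-x_j)$.
 Take $p=k$. By~\eqref{nondeg}, the Vandermonde determinant vanishes in $(K[x]/(x-a)^k)^{\otimes k}$.
 This is false, because it has degree $k-1$ in each variable. So $e_a^k(G)v\neq0$ for some $G$, which proves (a).

 (b) The only eigenvalue of $\Psi_a(1)=[e_a(1),f_a(1)]$ on $M_\psi$ is $\Res_a\psi\varpi\neq0$.
\end{proof}

\subsection{Separation into rhombi}$\ $

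\begin{defn}
 A nonempty set $\Ss$ of pairwise congruent divisors of bounded norm is \emph{stable} if
\begin{equation}\tag{$\star$}
  d\in\Ss,\ \ d(a)=k>0,\ \ d-\beta_a\notin\Ss\ \Longrightarrow\ d+\beta_a,\ldots,d+k\beta_a\in\Ss.
\end{equation}
\end{defn}

 Suppose that the weights of a rational module have a bounded number of poles.
 By Lemma~\ref{poles}(a), each congruence class of their divisors is a stable set of degree zero.
 We call $\sum_s\varrho^{i_s}_{u_s}$ \emph{$L$-separated} if the mutual distances of the $u_s$ are at least $L$.
 The following is proved in Appendix A.

\begin{prop}\label{separation}
 Let $\Ss$ be a stable set of degree zero. Then there are $N\geq0$ and $L\geq2$ with the following properties.

\noindent
 (a) For every $L'$, the set $\Ss$ contains an $L'$-separated sum of $N$ rhombi. If $\Ss\neq\{0\}$, then $N>0$.

\noindent
 (b) Let $d=\sum_{s=1}^N\varrho^{i_s}_{u_s}\in\Ss$ be $L$-separated. If $d+\beta_a\in\Ss$, then $a=u_s$ for some $s$.
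 If $d-\beta_a\in\Ss$, then $a=u_s\ominus\eta_{i_s}$ for some $s$.
\end{prop}

\begin{cor}\label{positive}
 Every element $d$ of a stable set of degree zero is positive.
\end{cor}

\begin{proof}
 By (a), the restriction of $d$ to each coset is balanced, with type in $\ZZ_+^3$. Fix a coset on which $d\neq0$.
 Take the elements of $\Ss$ that agree with $d$ outside this coset, and restrict them to it.
 They form a stable set of degree zero, different from $\{0\}$. By (a), its type is nonzero.
\end{proof}

\subsection{Rhombi in general position}$\ $

 For $n\in\ZZ^N$, we write $u\oplus n$ for the point with coordinates $u_s\oplus n_s\eta_{i_s}$.

\begin{prop}\label{rigid}
 Let $\bN\in\N$, and let $u_1,\ldots,u_N\in K$ be algebraically independent over $\CC$.
 Let $M\neq0$ be a rational module whose weights are all of the form $\psi_{u\oplus n}$.
 Then $M$ is a $\D_\bN$-module on which the generators of $\A$ act by~\eqref{formulas}.
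 In particular, $\Ann_\A M=P_\bN$.
\end{prop}

\begin{proof}
 We consider the weight $\psi=\psi_u$; the other weights are treated in the same way.
 Since boxes are independent, $e_a$ vanishes on $M_\psi$ unless $a=u_s$ for some $s$, and $f_a$ vanishes on it unless $a=u_s\ominus\eta_{i_s}$.
 By (R2), the operator $\psi(z)$ on $M_\psi$ is regular at all other points.

 Fix $s$, and write $a=u_s$, $i=i_s$. Define $E_s=e_a(1):M_\psi\to M_{\psi\phi_a}$.
 We have $f_a(1)E_s=-\Psi_a(1)$ on $M_\psi$ and $E_sf_a(1)=\Psi_a(1)$ on $M_{\psi\phi_a}$.
 So $E_s$ is bijective by Lemma~\ref{poles}(b).

 Let $0\neq v\in M_\psi$, and let $S=(\G\otimes K)/\Ann v$, a finite dimensional local algebra.
 The kernel of the map $g\otimes\gamma\mapsto e_a(g)\gamma v$ on $R\otimes S$ is an ideal.
 Let $S'$ be the quotient, and let $y\in S'$ be the image of the coordinate.
 Then $S\subset S'$, because $E_s$ is injective.
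 On $S'\subset M_{\psi\phi_a}$, the Cartan current acts as multiplication by $\psi(z)\phi_y(z)$, where $\psi(z)$ has coefficients in $S$.
 By the first paragraph, this product is regular at $a\ominus\eta_i$ and at $a\oplus\eta_j$ for $j\neq i$.

 Let $j\neq i$. Near $a\oplus\eta_j$, the function $\psi(z)$ is regular, and it has a simple zero modulo the maximal ideal of $S$.
 So it equals $z-z_j$ times a unit, for a unique $z_j\in S$. Regularity of $\psi\phi_y$ forces $z_j=y\oplus\eta_j$.
 Hence $y$ lies in $S$. We denote it by $x_s$, so that
  $$e_a(g)v=E_s\,g(x_s)v.$$
 Regularity at $a\ominus\eta_i$ shows that $(z-(x_s\ominus\eta_i))\psi(z)$ is regular there.
 Moreover, $\Psi_a(g)v=-f_a(1)e_a(g)v=\Psi_a(1)g(x_s)v$, so $(z-x_s)\psi(z)$ is regular at $a$.
 Doing this for all $s$, we see that $\psi(z)/\psi_x(z)$ has no poles on $\mathbb P^1$. It therefore equals $1$.

 The elements $x_s$ are determined by the zeros of $\psi(z)$, so they define commuting operators on $M$.
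 Their joint eigenvalues are algebraically independent, so $\CC(x_1,\ldots,x_N)$ acts on $M$.
 By (R3), $x_sE_s=E_s(x_s\oplus\eta_{i_s})$, and $E_s$ commutes with the other variables.
 By (R1), $E_sE_t=E_tE_s\phi_{x_t}(x_s)$ for $s\neq t$.
 Since $\rho^i_x\phi_x=\rho^i_{x\oplus\eta_i}$, the operators $T_s=E_s\prod_{t<s}\rho^{i_t}_{x_t}(x_s)^{-1}$ commute.
 Finally, $f_a(g)E_s=-\Psi_a(g)=-g(x_s)r_s$ on $M_\psi$. This gives~\eqref{formulas}.
 The last assertion holds because $\D_\bN$ is simple.
\end{proof}


\section{Finiteness of proper quotients}

 In Sections 4 and 5, $I$ is a nonzero proper ideal of $\A$.
 We put $A=\A/I$ and $\bar\G=\G/(I\cap\G)$. A \emph{weight of $\bar\G$} is a weight which kills $I\cap\G$.

\subsection{A bound on the number of poles}$\ $

 The following is proved in Appendix B.

\begin{prop}\label{bounded}
 There is a constant $C$ such that every weight of $\bar\G$, over any field $K$, is rational
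 with fewer than $C$ poles, counted with multiplicities.
\end{prop}

\subsection{Specialization of positive weights}$\ $

\begin{lem}\label{valuation}
 (a) Let $\Oo\supset\CC$ be a valuation ring of $K$, and let $\psi:\G\to\Oo$ be a positive weight.
 Then its divisor $d$ is supported on $\GG(\Oo)$.

\noindent
 (b) Let $\p\subset\p'$ be prime ideals of $\G$. If the weight of $\p$ is positive,
 then the weight of $\p'$ is positive of the same type.
\end{lem}

\begin{proof}
 Let $\m$ be the maximal ideal of $\Oo$. Reduction modulo $\m$ is injective on each coset of $\La$ in $\GG(\Oo)$,
 and types add when cosets merge. So a positive divisor supported on $\GG(\Oo)$ reduces to a positive divisor of the same type.
 Hence (b) follows from (a), applied to a valuation ring dominating $(\G/\p)_{\p'}$.

 To prove (a), put $p_m(d)=\sum_a d(a)a^m$. These numbers lie in $\Oo$ whenever $x^m\in R$,
 as one sees by expanding $\log\psi$. Suppose that (a) fails. After inverting the coordinate if necessary,
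 we may assume that the part $d'$ of $d$ supported outside $\Oo$ is nonzero.

 We first make an observation. Let $\delta\neq0$ be supported outside $\Oo$, with $p_m(\delta)\in\Oo$ for all $m\geq0$.
 Choose $b$ in its support such that $b/a\in\Oo$ for all $a$ in its support.
 Expanding the identity $\sum_a\delta(a)a^m\prod_{a'\in\mathrm{supp}\,\delta}(1-a/a')=0$ gives
 $p_m(\delta)\in b^{-1}\sum_{k>m}\Oo\,p_k(\delta)$. Iterating, we get
  $$p_m(\delta)\in b^{-n}\Oo\subset\m\qquad\text{for all}\ m\geq0,\ n\geq1.$$

 Apply this to $d'$, and let $d''$ be the translate of $d'$ by $\ominus b$. Then $p_m(d'')\in\m$ for all $m\geq0$.
 By the observation, the part of $d''$ outside $\Oo$ has its power sums in $\m$. Hence so does the part $d'''$ inside $\Oo$.
 The residue field has characteristic zero, so the reduction of $d'''$ vanishes.
 But $d'''$ is a translate of the restriction of $d$ to $b\oplus\GG(\Oo)$.
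 It is therefore positive of nonzero type, a contradiction.
\end{proof}

\begin{prop}\label{allpositive}
 Every weight of $\bar\G$ is positive. In particular, $c=1$ in the toroidal case.
\end{prop}

\begin{proof}
 By Lemma~\ref{valuation}(b), it suffices to consider a weight $\psi:\bar\G\to K$ whose kernel $\p$ is a minimal prime.
 We claim that $M=A\otimes_\G K$ is nonzero. The module $A_\p=A\otimes_{\bar\G}\bar\G_\p$ contains $\bar\G_\p\neq0$.
 If $M=0$, then $1\in A_\p\mathfrak q$ for a finitely generated ideal $\mathfrak q\subset\p\bar\G_\p$.
 This gives $A_\p=A_\p\mathfrak q$, which is impossible because $\mathfrak q$ is nilpotent.
 So $v=1\otimes1$ is a nonzero eigenvector of weight $\psi$.

 We do not yet know that $v$ is finite, so we pass to germs. Let $M\langle n\rangle$ be the direct limit of
 $\mathrm{Hom}_K(\mathfrak a,M)$ over the nonzero ideals $\mathfrak a\subset R_n\otimes K$.
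 Multiplication of the argument makes it a vector space over $K_n=K(x_1,\ldots,x_n)$, and this action commutes with that of $A$.
 A word $w$ of length $n$ in the letters $e,f$ defines the germ $v_w\in M\langle n\rangle$ of the map $G\mapsto w(G)v$.
 If $v_w\neq0$, it is an eigenvector of weight $\psi\prod_{l=1}^n\phi_{x_l}^{\pm1}$, so $3n<C$ by Proposition~\ref{bounded}.

 Choose $w$ of maximal length with $v_w\neq0$. The equalities $v_{ew}=v_{fw}=0$ say that the maps $g\mapsto e(g)v_w$ and
 $g\mapsto f(g)v_w$ kill a nonzero ideal of $R\otimes K_n$. By Lemma~\ref{finite}, $v_w$ generates a rational $A$-module
 over the algebraic closure of $K_n$. By Proposition~\ref{bounded} and Corollary~\ref{positive}, the weight of $v_w$ is positive.
 The restriction of its divisor to $x_l\oplus\La$ is $\pm\beta_{x_l}$, which has type $0$. Hence $n=0$, and $\psi$ is positive.

 In the toroidal case, a positive weight satisfies $\psi(0)=\psi(\infty)$, that is, $c^2=1$.
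\end{proof}

\subsection{The Harish-Chandra property}$\ $

\begin{thm}\label{HC}
 The algebra $\bar\G$ is finitely generated. For each $j\in A$, the bimodules $\G j\G$, $\G e(R)j\G$ and $\G f(R)j\G$
 are finitely generated both as left and as right $\G$-modules.
\end{thm}

\begin{proof}
 Let $\mathfrak b$ be the kernel of the map $R\otimes\G\to A$, $g\otimes\gamma\mapsto e(g)\gamma$.
 It is an ideal by Proposition~\ref{known}(a). We show that $(R\otimes\G)/\mathfrak b$ is integral over $\G$.
 By the valuative criterion, it suffices to consider a $K$-point $(a,\psi)$ of this ring and a valuation ring $\Oo\supset\psi(\G)$,
 and to prove that $a\in\GG(\Oo)$.

 For $\gamma\in I\cap\G$, both $e_0\gamma$ and $\gamma e_0$ vanish in $A$. So $\psi$ and $\psi\phi_a$ are weights of $\bar\G$,
 and both are positive. Since $\beta_a$ has type $0$, the divisor of $\psi$ must meet $a\oplus\La$.
 Now Lemma~\ref{valuation}(a) gives $a\in\GG(\Oo)$.

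 Thus $e(R)\G$ is a finitely generated right $\G$-module in $A$. The same holds for $f(R)\G$, with an ideal $\mathfrak b'$.
 By (R2), the $\G$-linear extension of $\Psi$ kills $\mathfrak b\mathfrak b'$. This ideal contains a monic polynomial in $x$,
 and in the toroidal case also a monic polynomial in $x^{-1}$. So the elements $\Psi(x^k)$, which generate $\bar\G$,
 satisfy monic linear recurrences with coefficients in $\bar\G$. Hence $\bar\G$ is finitely generated.

 Each bimodule in the statement lies in a power of $\bar\G+e(R)\G+f(R)\G$, which is finitely generated on the right.
 Since $\bar\G$ is Noetherian, this proves the assertion on the right. For the left, apply the same argument to $\theta(I)$.
\end{proof}

\begin{rem}
 In the language of~\cite{DFO}, $\bar\G$ is a Harish-Chandra subalgebra of $A$. This fails for $\G\subset\A$.
\end{rem}


\section{Proof of the main theorem}

\subsection{The horizontal generators}$\ $

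\begin{lem}\label{horizontal}
 Let $X\in\{e_0,f_0\}$ and $j\in A$. Then $\CC[X]j\subset\sum_{k<r}X^kjA$ for some $r$.
\end{lem}

\begin{proof}
 It suffices to find $r$ with $X^rj\in\sum_{k<r}X^kjA$.

 In the Yangian case, $\A$ is generated by $e_0,f_0,t_1$. The element $[e_0,f_0]$ is a scalar, $[e_0,t_1]=-e_1$, and
 $[e_0,[e_0,e_1]]=0$ by the cubic relation. So $\ad e_0$ is locally nilpotent, and likewise $\ad f_0$.
 Now expand the equality $(\ad X)^rj=0$.

 In the toroidal case, $\A=\E$ by Proposition~\ref{allpositive}.
 Let $\sigma$ be the automorphism from Proposition~\ref{known}(d), and put $B=\sigma(\G)$.
 By Theorem~\ref{HC} for the ideal $\sigma^{-1}(I)$, the right $B$-module $BjB$ is finitely generated.
 Apply the Cayley--Hamilton theorem to the left multiplication by $X\in B$.
\end{proof}

\subsection{Ideals are detected in general position}$\ $

\begin{prop}\label{detect}
 Every nonzero two-sided ideal $J\subset A$ contains an element whose left annihilator in $\G$ lies in $\p_\bN$ for some $\bN\in\N$.
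 The same holds for right annihilators.
\end{prop}

\begin{proof}
 The second statement follows from the first by applying $\theta$.
 Since $\bar\G$ is Noetherian, there is $j\in J$ whose right annihilator is a prime ideal $\p\subset\G$.
 Let $k=\dim\G/\p$, and let $K$ be the algebraic closure of the fraction field of $\G/\p$.
 By Theorem~\ref{HC}, $M=Aj\G\otimes_\G K$ is a nonzero rational module. We record two consequences of the same theorem.

\noindent
 (i) Let $j'\in Aj\G$. The ring $(\G\otimes\G)/\Ann j'\simeq\G j'\G$ is finite over $\G/\p$.
 Hence the quotient of $\G$ by the left annihilator of $j'$ has dimension at most $k$.

\noindent
 (ii) On each $\G j'\G$, the right action of $\G$ is integral over the left action.
 Hence the image of every weight of $M$ has transcendence degree at least $k$.

 Apply Proposition~\ref{separation} to one congruence class of weights of $M$.
 We get $N$, $L$, a type $\bN\in\N$, and a nonzero vector $v\in M_{\psi_u}$, where $u$ is $L'$-separated with $L'$ as large as we wish.

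 Fix a homomorphism $\ell:\La\to\ZZ$ with all $\ell(\eta_i)\neq0$, and a coset of $\La$ containing some $u_t$.
 Among the $u_t$ in this coset, let $u_s$ be one that maximizes $\ell$.
 Choose $\varepsilon=\pm1$ with $\ell(\varepsilon\eta_{i_s})>0$.
 For $r\geq0$, let $u(r)$ be obtained from $u$ by replacing $u_s$ with $u_s\oplus\varepsilon r\eta_{i_s}$.
 The distance from this point to the other $u_t$ is at least $\max(L'-r,\kappa r)$, where $\kappa>0$ depends only on $\ell$.
 So we may assume that all $u(r)$ are $L$-separated.

 Put $X=e_0$ if $\varepsilon=1$, and $X=f_0$ if $\varepsilon=-1$.
 The component of $X^rv$ of weight $\psi_{u(r)}$ is a sum of products of local operators,
 one for each ordering of the $r$ boxes along the ray.
 By Proposition~\ref{separation}(b), only the natural ordering contributes.
 By the same statement and Lemma~\ref{poles}(b), each factor in that product is injective.
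 So this component is nonzero for every $r$.

 By Lemma~\ref{horizontal} and (i), the whole space $\CC[X]v$ is killed by one ideal $\mathfrak a\subset\G$ with $\dim\G/\mathfrak a\leq k$.
 Thus $\mathfrak a$ vanishes at all the weights $\psi_{u(r)}$.
 It therefore vanishes at the weight obtained by replacing $u_s$ with a new indeterminate. Together with (ii), this gives
  $$\trdeg\CC(u_t\mid t\neq s)+1\ \leq\ k\ \leq\ \trdeg\CC(u_1,\ldots,u_N).$$
 So $u_s$ is transcendental over the other $u_t$. In particular, it is the only one in its coset.
 The coset was arbitrary, so $u_1,\ldots,u_N$ are algebraically independent, and $\ker\psi_u=\p_\bN$.

 Write $v$ as a $K$-linear combination of finitely many elements of $J$.
 The product of their left annihilators kills $v$, so one of these annihilators lies in $\p_\bN$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}\label{end}$\ $

 By Lemma~\ref{valuation}(b), the weight of any prime containing $\p_\bN$ has type $\bN$.
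 So the ideals $\p_\bN$ are pairwise comaximal, and hence so are the $P_\bN$.
 It follows that $\A/P_F\simeq\prod_{\bN\in F}A_\bN$ and that the map $F\mapsto P_F$ is injective.
 Also $P_F\cap\G\neq0$, since $\G$ is a domain.

 Let $I$ be a nonzero proper ideal, and put $F=\{\bN\in\N\mid I\cap\G\subset\p_\bN\}$.
 This set is finite by Proposition~\ref{bounded}. We prove that $I=P_F$.

 Fix $\bN\in F$. First, $\p_\bN$ is a minimal prime of $\bar\G$. Indeed, the weight of a smaller prime is positive of type $\bN$,
 by Proposition~\ref{allpositive} and Lemma~\ref{valuation}(b). Its divisor meets at most $N$ cosets of $\La$,
 so its transcendence degree is at most $N=\dim\G/\p_\bN$.

 Thus $S=\bar\G_{\p_\bN}$ is an Artinian local ring. Choose a coefficient field in it, with algebraic closure $K$,
 and let $S_K$ be the extension of scalars. By Theorem~\ref{HC}, $M=A\otimes_\G S_K$ is a rational module.
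 It is generated by the nonzero subspace $1\otimes S_K$, which lies in $M_{\psi_u}$ for algebraically independent $u_1,\ldots,u_N$.
 These points are at infinite distance from each other. The number $N$ of Proposition~\ref{separation} is determined by the type,
 so part (b) of that proposition shows that all weights of $M$ have the form $\psi_{u\oplus n}$.
 By Proposition~\ref{rigid}, $\Ann_\A M=P_\bN$. This has two consequences:

$\circ$
 $I\subset P_\bN$;

$\circ$
 each $j\in P_\bN/I$ vanishes in $A\otimes_\G S$, so its right annihilator is not contained in $\p_\bN$.

\noindent
 By the first, $J=P_F/I$ is an ideal of $A$. By the second and Proposition~\ref{detect}, $J=0$.

 This proves the bijection. It follows that $P_\bN$ is maximal, so the domain $A_\bN\subset\D_\bN$ is simple.
 Finally, $F$ depends only on $I\cap\G\neq0$, so $I$ is generated by $I\cap\G$. \qed


\section{Applications}

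\subsection{Prime and primitive spectra}$\ $

 Let $\ddot{\A}$ be $\ddot{Y}_{h_1,h_2,h_3}(\gl_1)$ or $\ddot{U}_{q_1,q_2,q_3}(\gl_1)$.
 Let $\mathcal Z$ be its central subalgebra $\CC[\psi_0,\psi_1]$, respectively $\CC[\psi_0^{\pm1}]$.

\begin{cor}
 The prime ideals of $\ddot{\A}$ are the ideals $\mathfrak q\ddot{\A}$, for $\mathfrak q\subset\mathcal Z$ prime, and
 the kernels of the maps $\ddot{\A}\to A_\bN$, for $\bN\in\ZZ_+^3$
 (two for each $\bN$ in the toroidal case, according to $\psi_0=\pm1$).
 A prime ideal is primitive if and only if its intersection with $\mathcal Z$ is maximal.
\end{cor}

\begin{proof}
 Let $P$ be prime and $\mathfrak q=P\cap\mathcal Z$. Suppose that $\mathfrak q$ is maximal.
 By Theorem~\ref{main}, the nonzero primes of $\A$ are the maximal ideals $P_\bN$.
 The zero ideal is primitive: by Proposition~\ref{bounded}, a simple highest weight module with a nonrational highest weight is faithful.

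 Suppose that $\mathfrak q$ is not maximal. Then $P$ is not primitive, by Schur's lemma in countable dimension.
 The algebraic closure $K$ of the fraction field of $\mathcal Z/\mathfrak q$ is isomorphic to $\CC$ over the field generated by the parameters,
 and the central charge does not lie in that field. So $\ddot{\A}\otimes_{\mathcal Z}K$ is simple by Theorem~\ref{main}.
 Since $\ddot{\A}$ is free over $\mathcal Z$, the ideal $\mathfrak q\ddot{\A}$ is the unique prime over $\mathfrak q$.
\end{proof}

\subsection{Spherical double affine Hecke algebras}$\ $

 In the toroidal case, $\pi_\bN(t_m)=\sum_sx_s^m/(q_{i_s}^m-1)$. Define $\epsilon^\pm_k\in\G\subset\E$ by
  $$\sum_{k\geq0}\epsilon^\pm_k(-w)^k=\exp\Bigl(-\sum_{m>0}(q_1^{\pm m}-1)\,t_{\pm m}\frac{w^m}{m}\Bigr).$$
 Then $\pi_{(N,0,0)}(\epsilon^\pm_k)$ is the $k$th elementary symmetric function of $x_1^{\pm1},\ldots,x_N^{\pm1}$.

\begin{cor}
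 We have $\E/(\epsilon^+_{N+1})\simeq\prod_{n=0}^NA_{(n,0,0)}$ and
 $\E/(\epsilon^+_{N+1},\ \epsilon^+_N\epsilon^-_N-1)\simeq A_{(N,0,0)}$.
\end{cor}

\begin{proof}
 By Theorem~\ref{main}, we only need to find the homomorphisms $\pi_\bN$ that kill these elements.
 If $x_s$ has color $i\neq1$, then by the $q$-binomial theorem the coefficient of $x_s^k$ in $\pi_\bN(\epsilon^+_k)$ is
 $\prod_{l=1}^k(q_i^{l-1}-q_1)/(1-q_i^l)\neq0$. So $\epsilon^+_{N+1}$ is killed exactly for $\bN=(n,0,0)$ with $n\leq N$.
 The second relation selects $n=N$.
\end{proof}

 For algebraically independent $q_1,q_2$, the algebra $A_{(N,0,0)}$ is the spherical double affine Hecke algebra of $GL_N$, by~\cite{SV1}.
 So that algebra is presented by the relations of $\E$ and two more.

\subsection{The isomorphism problem}$\ $

\begin{cor}
 The elliptic Hall algebras with generic parameters $(q_i)$ and $(q'_i)$ are isomorphic if and only if
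 $(q'_i)$ is a permutation of $(q_i)$ or of $(q_i^{-1})$.
\end{cor}

\begin{proof}
 The relations are symmetric in the $q_i$, and exchanging $e$ with $f$ inverts the parameters.

 Conversely, let $N\geq2$. Then $A_\bN$ contains $\bigoplus_{k\geq0}\pi_\bN(\G e_0^k)$, so its Gelfand--Kirillov dimension is at least $3$.
 Hence the simple quotients of $\E$ of dimension $2$ are the three algebras with $N=1$.
 These are the quantum tori $\CC\langle x^{\pm1},T^{\pm1}\rangle/(xT-q_iTx)$.
 The commutators of units in such a torus form the group $q_i^{\ZZ}$.
 So an isomorphism forces $q'_i=q_i^{\pm1}$ after a permutation. The three signs agree, since $q'_1q'_2q'_3=1$ and $\La\simeq\ZZ^2$.
\end{proof}

\subsection{The second central charge}$\ $

 The algebra $\E$ has a two dimensional central extension~\cite{BS,M}. Its central quotients $\E_{\gamma,c}$ are given by the relations
 (TT0--TT6) of~\cite[Section 8.1]{T}, with a numerical $\gamma^{1/2}$ and with the constant terms of $\psi^\pm(z)$ equal to $c^{\pm1}$.
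 The case $\gamma=1$ is covered by Theorem~\ref{main}. The following complement is proved in Appendix B.

\begin{thm}\label{second}
 If $\gamma^2\neq1$, then $\E_{\gamma,c}$ is simple.
\end{thm}


\appendix

\section{Proof of Proposition~\ref{separation}}

\subsection{Divisors of bounded diameter}$\ $

 We write $[a]$ for the divisor of the point $a\in\La$. Thus
  $$\beta_a=\sum_{i=1}^3\bigl([a+\eta_i]-[a-\eta_i]\bigr),\qquad \varrho^i_a=[a]+[a-\eta_i]-[a+\eta_j]-[a+\eta_k].$$

\begin{lem}\label{lattice}
 Let $\Ss$ be a stable set of divisors on $\La$, of degree $\geq0$, whose supports have bounded diameter.
 Then every nonzero element of $\Ss$ is a rhombus.
\end{lem}

\begin{proof}
 The \emph{$i$-lines} are the fibers of $\ell_i$. The \emph{$i$-profile} of a divisor is the list of its sums over the $i$-lines.
 A box has zero sum on every line, so all elements of $\Ss$ have the same three profiles.

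\medskip\noindent
 $\bullet$ \emph{Case 1: all three profiles are nonzero.}

 Every element of $\Ss$ meets a fixed $1$-line and a fixed $2$-line. Norms and diameters are bounded, so $\Ss$ is finite.
 Since the degree is $\geq0$, the sum $D$ over some $1$-line is positive.
 Identify this line with $\ZZ$, so that $\beta_y$ restricts on it to $[y+1]-[y-1]$.

 Fix $\delta_0\in\Ss$. Among the elements $\delta_0+\sum_{y\in\ZZ}n_y\beta_y$ of $\Ss$, let $\delta$ be the lexicographically smallest one.
 Here two sequences $(n_y)$ are compared at the largest index where they differ. Put $c_y=0$ for $y\ll0$, and
  $$c_y=\max(0,\delta(y)+c_{y-1}),\qquad \delta^{(y)}=\delta+\sum_{y'\leq y}c_{y'}\beta_{y'}.$$
 The value of $\delta^{(y-1)}$ at $y$ is $\delta(y)+c_{y-1}$, and $\delta^{(y-1)}-\beta_y\notin\Ss$ by minimality.
 By $(\star)$ and induction, all $\delta^{(y)}$ lie in $\Ss$.
 But $c_y\geq\sum_{y'\leq y}\delta(y')=D>0$ for large $y$. So $\Ss$ is infinite, and this case does not occur.

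\medskip\noindent
 $\bullet$ \emph{Case 2: one profile, say the first, is zero.}

 Number the $1$-lines so that $\ell_1(\eta_2)=1$. Let $0\neq\delta\in\Ss$, and let $B\leq T$ be the extreme lines that meet its support.
 On each of them $\delta$ takes a positive value. If $\delta(a)>0$ with $a$ on the line $T$, then $\delta\pm\beta_a\in\Ss$ for some sign, by $(\star)$.
 This move raises $T$ by one and changes no line below $T-1$. If $T-B\geq2$, repeating it produces unbounded diameters.
 So $T-B\leq1$ for all nonzero elements. If $T=B$, a single move gives $T-B=2$. Hence $T=B+1$.

 It follows that the move at $a$ must empty the line $B$. By symmetry, a move at a positive point of the line $B$ must empty the line $T$.
 Therefore
  $$\delta|_B=\pm\bigl([a-\eta_2]-[a+\eta_3]\bigr),\qquad \delta|_T=\pm\bigl([b+\eta_2]-[b-\eta_3]\bigr),$$
 where $b$ is the point of the line $B$ with $\delta(b)=1$. The second sign is determined by $\delta(a)>0$.
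 If $b=a-\eta_2$, we get $\delta=\varrho^2_a$. If $b=a+\eta_3$, we get $\delta=\varrho^3_b$.
\end{proof}

\subsection{The general case}$\ $

 A \emph{splitting of length $N$} is a sequence in $\Ss$ of the form
  $$d_n=\sum_{s=1}^N u_{s,n}\oplus\delta_s.$$
 Here the $\delta_s$ are fixed nonzero divisors on $\La$, the symbol $\oplus$ denotes translation, and
 the mutual distances of $u_{1,n},\ldots,u_{N,n}$ tend to infinity. A constant sequence is a splitting.
 The length is bounded because the norms are. Choose a splitting of maximal length $N$; then $N>0$ unless $\Ss=\{0\}$.

 Fix a nonprincipal ultrafilter on the set of indices $n$. Let $\Ss_s$ be the set of divisors $\delta$ on $\La$ such that
  $$d_n+u_{s,n}\oplus(\delta-\delta_s)\in\Ss\qquad\text{for almost all}\ n.$$
 For almost all $n$, the other pieces are far from any given finite part of $u_{s,n}\oplus\La$.
 So $\Ss_s$ inherits $(\star)$ and the bound on norms, and is stable.

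 We claim that the diameters in $\Ss_s$ are bounded. Otherwise, take a sequence $\delta^{m}\in\Ss_s$ with diameters tending to infinity.
 Since norms are bounded, a subsequence is a splitting of length at least $2$.
 Substitute $\delta^m$ for $\delta_s$ in $d_{n(m)}$, choosing $n(m)$ so that the result lies in $\Ss$ and
 the other pieces are at distance at least $m$ from it. This is a splitting of length greater than $N$, a contradiction.

 By Lemma~\ref{lattice}, each $\delta_s$ of degree $\geq0$ is a rhombus, so it has degree $0$.
 The degrees of the $\delta_s$ add up to $0$. Hence \emph{all pieces of any splitting of length $N$ are rhombi}. This proves (a).

 Suppose that (b) fails for every $L$. Then there are $n$-separated sums $d_n\in\Ss$ of $N$ rhombi,
 and elements $d_n+\varepsilon\beta_{a_n}\in\Ss$ that are not of the stated form.
 Pass to a subsequence on which the colors and the sign $\varepsilon$ are constant.
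 If $a_n$ moves away from all the rhombi, we get a splitting of length $N+1$, which is impossible.
 Otherwise, we may assume that $a_n=u_{s,n}\oplus\lambda$, where $u_{s,n}$ is the position of the $s$th rhombus and $s,\lambda$ are fixed.
 The divisor $\varrho^i_0+\varepsilon\beta_\lambda$, with $i=i_s$, is then a piece of a splitting of length $N$, so it is a rhombus.
 Comparing profiles, we see that it equals $\varrho^i_{r\eta_i}$ for some $r\in\ZZ$.
 Up to sign, $\varrho^i_{r\eta_i}-\varrho^i_0$ is a sum of $|r|$ distinct boxes.
 Hence $(\varepsilon,\lambda)$ is $(1,0)$ or $(-1,-\eta_i)$, contrary to our assumption. \qed


\section{Proofs of Proposition~\ref{bounded} and Theorem~\ref{second}}

\subsection{Proof of Proposition~\ref{bounded}}$\ $

 Extend a word $w$ of length $n$ to $R_n\otimes\G$ by $w(G\otimes\gamma)=w(G)\gamma$.
 We say that $F\in R_n\otimes\G$ \emph{kills} $w$ if $w(FR_n)\subset I$.

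\medskip\noindent
 $\bullet$ \emph{Step 1: some word $f^ae^b$ is killed by a nonzero $F$.}

 Write a nonzero $\xi\in I$ as a sum of components $\xi_{a,b}\in\A^-_a\otimes\A^+_b\otimes\G$.
 Let $y_1,\ldots,y_a$ and $x_1,\ldots,x_b$ be the variables of $\Sigma=\Sigma_a\otimes\Sigma_b$, and put
  $$p(g)=\sum_ig(x_i)-\sum_jg(y_j).$$
 The operator $\ad t_m$ acts on the $(a,b)$-component as multiplication by $p(x^m)$.
 The kernels of the maps $\G\to\Sigma_a\otimes\Sigma_b$, $t_m\mapsto p(x^m)$, are prime.
 They are pairwise distinct, since the rational function $\sum_{m>0}p(x^m)w^{-m}$ determines $a$ and $b$.
 Choose a nonzero component whose kernel is minimal, and apply an element that lies in the other kernels but not in this one.
 By Proposition~\ref{known}(c), we may then assume that $\xi=\xi_{a,b}$.

 Let $z_1,\ldots,z_n$ be all $n=a+b$ variables, and let $\Delta$ be their Vandermonde determinant. The identity
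\begin{equation}\label{hankel}
  \det\bigl(p(g_ig'_j)\bigr)_{i,j=1}^n=(-1)^a\det\bigl(g_i(z_k)\bigr)\det\bigl(g'_j(z_k)\bigr)
\end{equation}
 shows that the algebra generated by the $p(g)$ contains $\Delta^2\Sigma_n$.
 It then contains $\Delta^2\Sigma$, because $\Sigma$ is generated by $\Sigma_n$ and the $p(g)$.
 So $\Delta^2\Sigma\,\xi\subset I$.

 By Proposition~\ref{known}(c), we may identify $\A^-_a\otimes\A^+_b$ with an ideal $\mathfrak l\subset\Sigma$.
 Then $\xi$ becomes an element $F_0\in\Sigma\otimes\G$, and $F_0\,\mathfrak l=\mathfrak l\,\xi$.
 Hence $F=\Delta^2F_0$ kills $f^ae^b$.

\medskip\noindent
 $\bullet$ \emph{Step 2: we may take $F\in R_n$.}

 Let $F$ kill $w=f^ae^b$, and suppose that $F$ has positive degree in the $t_m$.
 Adjoin a letter $e$ with the variable $z$. Let $F^z$ be obtained from $F$ by the substitution $t_m\mapsto t_m+z^m$.
 Multiplying on the right, we see that $F^z$ kills $we$. Multiplying on the left, we see that $F$ kills $ew$.
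 By (R1) and (R2), $DF$ then kills $we$, where $D=\prod_j(z-y_j)\prod_i\zeta(x_i,z)$.
 So $D(F^z-F)$ kills $we$.

 If $F_{\mathrm{top}}$ is the leading homogeneous part of $F$, then that of $F^z-F$ is
 $\sum_mz^m\,\partial F_{\mathrm{top}}/\partial t_m\neq0$. Thus the degree has dropped by one, and we conclude by induction.

\medskip\noindent
 $\bullet$ \emph{Step 3: the word $\Psi^n$ is killed by a nonzero $G\in R_n$.}

 Let $0\neq G\in R_n$ kill $w=\Psi^pf^ae^b$, with variables $x_1,\ldots,x_n$ and $a\geq1$. Evaluate $ew$ on the multiples of
  $$G\cdot\prod_{p+1<j\leq p+a}(z-x_j)\cdot\prod_{i\leq p\ \text{or}\ i>p+a}\zeta(z,x_i),$$
 and move the letter $e(z)$ to the right, as in~\eqref{convert}. Only its commutator with $f(x_{p+1})$ survives.
 The values of $ew$ and $we$ lie in $I$. So $\Psi^{p+1}f^{a-1}e^b$ is killed by a nonzero polynomial.
 When $a=0$, formula~\eqref{convert} converts the letters $e$ in the same way.

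\medskip\noindent
 $\bullet$ \emph{Step 4: conclusion.}

 We may assume that $G$ is a polynomial, of degree less than $C$ in each variable.
 For a weight of $\bar\G$, let $\mathfrak r\subset R_K$ be the largest ideal killed by $\Psi$.
 By~\eqref{nondeg}, $G=0$ in $(R_K/\mathfrak r)^{\otimes n}$.
 So $1,x,\ldots,x^{C-1}$ are linearly dependent modulo $\mathfrak r$, and $\dim R_K/\mathfrak r<C$. \qed

\subsection{Proof of Theorem~\ref{second}}$\ $

 The algebra $\E_{\gamma,c}$ has a triangular decomposition with the same halves $\A^\pm$, see~\cite{BS}.
 Its Cartan part $\G$ is now a Heisenberg algebra. We have $[t_m,t_{m'}]=0$ for $m+m'\neq0$, and
  $$[t_m,e(g)]=\gamma^{-|m|/2}e(x^mg),\qquad [t_m,f(g)]=-\gamma^{|m|/2}f(x^mg).$$
 The commutator $[e(z),f(y)]$ is the sum of a $\psi^+$-term supported at $z=\gamma y$ and a $\psi^-$-term supported at $z=\gamma^{-1}y$.
 Let $I$ be a nonzero ideal. We repeat Steps 1--3 with the following changes.

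 In Step 1, we use only the $t_m$ with $|m|\geq m_0$, where $m_0$ is so large that they commute with the $\G$-factors of $\xi$.
 For $m\geq m_0$, they act by $p(x^m)$ after a rescaling of the variables, and the kernels are again distinct primes.
 Apply~\eqref{hankel} with $g_i\in x^{m_0}\CC[x]$ and $g'_j\in\CC[x]$.
 It shows that the algebra generated by these $p(x^m)$ contains $Q\cdot\CC[z_1,\ldots,z_n]^{\mathfrak S_n}$ for some $Q\neq0$.
 So it contains $Q$ times the algebra generated by the separate sums $\sum x_i^m$ and $\sum y_j^m$, $m\geq m_0$.
 By~\eqref{hankel} for each set of variables, it contains a nonzero ideal of $\CC[y]^{\mathfrak S_a}\otimes\CC[x]^{\mathfrak S_b}$.
 The indices $m\leq-m_0$ give the same for the inverse variables, and the products span a nonzero ideal of $\Sigma$.
 The rest of Step 1 is unchanged.

 In Step 2, the substitution is $t_m\mapsto t_m+\gamma^{-|m|/2}z^m$, and $z-y_j$ is replaced by $(z-\gamma y_j)(z-\gamma^{-1}y_j)$.
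 The same replacement is made in Step 3. Since $\gamma\neq\gamma^{-1}$, one more linear factor kills the $\psi^-$-term
 of the surviving commutator and keeps its $\psi^+$-term.

 We obtain a nonzero Laurent polynomial $G$ such that $G\cdot\psi^+(x_1)\cdots\psi^+(x_n)$ has all its coefficients in $I$.
 The series $\psi^+(x_1)\cdots\psi^+(x_n)$ is invertible. So the coefficients of $G$ lie in $I$, and $1\in I$. \qed


\end{document}
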